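\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\bF}{\mathbf F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Rs}{R_{\mathrm s}}
\newcommand{\Rw}{R_{\mathrm w}}
\newcommand{\Pac}{P_{\mathrm{ac}}(H)}

\title{The sharp range of dispersive estimates for Schr\"odinger operators with scaling-critical potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H=-\Delta+V$ on $\R^n$, $n\ge3$, where $V$ belongs to $L^{n/2}$ or to its closure in weak $L^{n/2}$, and suppose that $H$ has no eigenvalue or resonance in $[0,\infty)$. We prove that $e^{-itH}\Pac$ decays from $L^{p'}$ to $L^p$ at the free rate $|t|^{-\nu}$, $\nu=n(\frac12-\frac1p)$, whenever $\nu<\min\{\frac32,\frac{n+1}{n-1}\}$. No smoothness, sign or size condition is imposed on $V$. Above this threshold the estimate fails for a small, smooth, non-negative potential in $L^{n/2}$.
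\end{abstract}

\section{Introduction and main results}

In \cite{Miz}, Mizutani extended the uniform Sobolev estimates of Kenig, Ruiz and Sogge \cite{KRS} to Schr\"odinger operators $H=-\Delta+V(x)$ on $\R^n$ with large scaling-critical potentials. From them he deduced global Strichartz estimates, extending work of Goldberg \cite{Gol} and Beceanu \cite{Bec}. Such estimates describe the decay of $e^{-itH}$ only on average in time. Here we prove decay at each fixed time under the same hypotheses, and we find how fast it can be.

The estimate in question is the \emph{dispersive estimate}
\begin{equation}\label{disp}
\|e^{-itH}\Pac f\|_{p}\le C|t|^{-\nu}\|f\|_{p'},\qquad \nu=n\Big(\frac12-\frac1p\Big),
\end{equation}
where $\Pac$ projects onto the absolutely continuous subspace. For $V=0$ it holds whenever $2\le p\le\infty$. By Keel and Tao \cite[Theorem 10.1]{KT}, a single case of \eqref{disp} with $\nu>1$ implies all admissible Strichartz estimates, including the endpoint.

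Most earlier work concerns $p=\infty$. Journ\'e, Soffer and Sogge \cite{JSS} and Yajima \cite{Yaj} treated potentials with enough decay and regularity. When $n=3$ no regularity is needed, and scaling-critical classes were reached by Rodnianski and Schlag \cite{RS} and by Beceanu and Goldberg \cite{BG1}. When $n\ge4$, Goldberg and Visan \cite{GV} showed that the case $p=\infty$ can fail for compactly supported potentials with fewer than $(n-3)/2$ derivatives. Accordingly, positive results have either assumed smoothness \cite{CCV,EG} or lost derivatives \cite{Vod}. Erdo\u gan, Goldberg and Green \cite{EGG} extended the counterexample to all $p>2n/(n-3)$. This is also the exponent at which the uniform Sobolev estimates of \cite{Miz} stop.

It is therefore natural to ask whether \eqref{disp} holds for all $p<2n/(n-3)$ when $V$ is merely in $L^{n/2}$. We show that it does for $n\le5$ and does not for $n\ge6$, and we determine the critical exponent in every dimension.

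\medskip\noindent\emph{Notation.}
We write $A\lesssim B$ for $A\le CB$, $\la x\ra=(1+|x|^2)^{1/2}$, and $\|\cdot\|_p$ for the norm of $L^p(\R^n)$. The pairing $\la f,g\ra=\int fg$ is bilinear. We put $R_0(z)=(-\Delta-z)^{-1}$ and $R(z)=(H-z)^{-1}$. For $0\le a\le n/2$ the exponent $[a]\in[1,2]$ is defined by
\[
1/[a]=1/2+a/n .
\]
Thus $p'=[\nu]$ in \eqref{disp}, and $[1]=2n/(n+2)$. The Stein--Tomas exponent is $\rho_*=2(n+1)/(n+3)$. For functions $F(t,x)$ we abbreviate $L^a_tL^b_x$ to $L^aL^b$ and set
\[
\widetilde F(k)=\int e^{ikt}F(t,\cdot)\,dt,\qquad \widehat F(k,\xi)=\iint e^{ikt-ix\cdot\xi}F(t,x)\,dt\,dx .
\]

\subsection{Main results}

Let $n\ge3$, and let $L^{n/2,\infty}_0$ be the closure of $C_0^\infty(\R^n)$ in weak $L^{n/2}$. It contains $L^{n/2}$. For real $V\in L^{n/2,\infty}_0$ we define $H$ as a form sum. Our spectral assumption is the one used for Strichartz estimates in \cite{Miz}:
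\begin{equation}\label{reg}
\zeta\ge0,\quad u\in L^{\frac{2n}{n-2},2},\quad u+R_0(\zeta+i0)Vu=0\qquad\Longrightarrow\qquad u=0 .
\end{equation}
It says that $H$ has no eigenvalue or resonance in $[0,\infty)$. If $V\in L^{n/2}$, it only has to be checked at $\zeta=0$ \cite[Lemma 1.3]{Miz}. Define $\nu_n$ and $p_n$ by
\[
\nu_n=n\Big(\frac12-\frac1{p_n}\Big)=\min\Big\{\frac32,\frac{n+1}{n-1}\Big\}.
\]
Explicitly, $p_3=\infty$, $p_4=8$, and $p_n=2n(n-1)/(n^2-3n-2)$ for $n\ge5$.

\begin{theorem}\label{main}
Let $n\ge3$, and let $V\in L^{n/2,\infty}_0$ be real and satisfy \eqref{reg}. Then \eqref{disp} holds for every $2\le p<p_n$, all $t\ne0$ and all $f\in L^2\cap L^{p'}$.
\end{theorem}

The exponent $p_n$ cannot be increased, even for very regular potentials.

\begin{theorem}\label{counter}
Let $n\ge4$ and $\varepsilon>0$. There is $V\in C^\infty(\R^n)$ with $V\ge0$ and $\|V\|_{n/2}+\|V\|_\infty\le\varepsilon$ such that $e^{-iH}$ is unbounded from $L^{p'}$ to $L^p$ for every $p_n<p\le\infty$.
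\end{theorem}

For small $\varepsilon$ this potential satisfies \eqref{reg}, and $\Pac=I$.

\begin{remark}
For $n=4,5$ we have $p_n=2n/(n-3)$, so Theorem \ref{main} matches the counterexamples of \cite{EGG}. For $n\ge6$ we have $p_n<2n/(n-3)$, and the obstruction is of a different kind. A wave packet moving very fast along a long tube sees a static potential as a time-dependent potential in the $n-1$ transverse variables. That potential can refocus the packet at little cost in $L^{n/2}$.
\end{remark}

\begin{remark}
Since $\nu_n>1$, Theorem \ref{main} contains the admissible Strichartz estimates of \cite{Miz}. We know of no earlier lossless estimate of the form \eqref{disp} for general $V\in L^{n/2}$ when $n\ge4$. The endpoint $p=p_n$ is not decided here.
\end{remark}

We now describe the proof and the plan of the paper. At energies of size one, the Born series for $R(k^2+i0)$ can be written in terms of chains of spherical waves separated by potentials. The decay comes from the longest wave in the chain, and the difficulty lies in the scatterings next to it. Three estimates are available for such a scattering: conservation of energy, the Stein--Tomas theorem, and the bound for the energy flux through a light cone. They are collected in Section \ref{sec:prel}.

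Section \ref{sec:chain} contains the main estimate, which is for chains of any length. The flux bound deteriorates at small scattering angles, but then only a thin tube of the potential matters. For $n\ge5$ the two effects cancel exactly at $\nu=\nu_n$, for every angle. Section \ref{sec:disp} deduces Theorem \ref{main}, using the resolvent bounds of \cite{Miz} to handle large potentials. Theorem \ref{counter} is proved in Section \ref{sec:counter}. Appendix \ref{app} records the interpolation facts we use.

Several of the tools are borrowed. Norms that are integrable in the time variable of the wave equation, and the use of Wiener's lemma, come from \cite{Bec,BG1,BG2}. The flux lemma is of the same type as Tataru's null frame estimates \cite{Tat}. The angular Whitney decomposition follows \cite{TVV}, and the combination of restriction estimates with spatial localization goes back to \cite{Fef}.

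\section{Preliminaries}\label{sec:prel}

In Sections \ref{sec:prel} and \ref{sec:chain}, $0<\delta<1/10$ is a small number, $N=100n$, and $N_0$ is sufficiently large in terms of $n$ and $\delta$. Implicit constants may depend on $\delta$.

\subsection{Wave kernels}

Fix $\varphi\in C_0^\infty(-1,1)$ such that $\widetilde\varphi$ vanishes to order $N_0$ at $0$ and has no zero in $[1/4,4]$.

\begin{definition}
A \emph{wave kernel of length} $\ell\ge1$ is a function $K(t,x)=\varphi(t-|x|)b(x)$, where $b$ is supported in $\ell/2\le|x|\le2\ell$ and satisfies, in polar coordinates,
\[
|\partial_r^j\partial_\vartheta^\gamma b(r\vartheta)|\le \ell^{-\frac{n-1}2-j+(\frac12-\delta)|\gamma|},\qquad j+|\gamma|\le N_0 .
\]
It has \emph{directions in} $\omega\subset\mathbb S^{n-1}$ if $b$ is supported in the cone $\R_+\omega$.
\end{definition}

We write $KF$ for space-time convolution, and $\widetilde K(k)$ for convolution with $\widetilde\varphi(k)e^{ik|x|}b(x)$. Let
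\[
W_{\ell,\omega}(k,\xi)=\la k\ra^{-N}\Big(\ell\,\big\la\ell(|\xi|-|k|)\big\ra^{-2}\one_\Gamma(k,\xi)+\ell^{-N}\la\xi\ra^{-N}\Big),
\]
where $\Gamma$ is the set on which $\ell^{-\delta}\le|k|\le\ell^\delta$, $|k|/2\le|\xi|\le2|k|$ and $\xi/k\in\R_+\omega$.

\begin{lemma}\label{mult}
If $K$ has length $\ell$ and directions in $\omega$, then $|\widehat K|\lesssim W_{\ell,\omega}$.
\end{lemma}

\begin{proof}
We have $\widehat K=\widetilde\varphi(k)\int e^{ik|x|-ix\cdot\xi}b\,dx$. Call a quantity negligible if it is bounded by the second term of $W_{\ell,\omega}$. If $|k|\notin[\ell^{-\delta},\ell^\delta]$, the factor $\widetilde\varphi(k)$ makes $\widehat K$ negligible. If $|k|$ lies in this interval and $|\xi|\notin[|k|/2,2|k|]$, each integration by parts gains $\ell^{-1/2}(|k|+|\xi|)^{-1}$, with the same conclusion.

In the remaining case we apply stationary phase in $\vartheta$. The large parameter is $r|\xi|\gtrsim\ell^{1-\delta}$, so each term of the expansion gains $\ell^{-\delta}$. Up to a negligible error, the angular integral is
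\[
\sum_\pm e^{\mp ir|\xi|}(r|\xi|)^{-\frac{n-1}2}b_\pm(r,\xi),
\]
where $b_\pm$ has the same radial bounds as $b$ and vanishes unless $\pm\xi\in\R_+\omega$. Integration by parts in $r$ finishes the proof, since $\widetilde\varphi(k)$ absorbs the factor $|\xi|^{-(n-1)/2}$.
\end{proof}

Put $\|f\|_{\ell,\omega,k}^2=\int W_{\ell,\omega}(k,\xi)|\widehat f(\xi)|^2d\xi$. Since $W_{\ell,\omega}\lesssim\ell$ and $\int W_{\ell,\omega}\,dk\lesssim1$, Lemma \ref{mult} gives
\begin{equation}\label{K2}
\begin{gathered}
|\la\widetilde K(k)f,g\ra|\lesssim\|f\|_{\ell,\omega,k}\|g\|_{\ell,-\omega,k},\qquad
\|\widetilde K(k)f\|_2\lesssim\ell^{1/2}\|f\|_{\ell,\omega,k},\\
\|K(t,\cdot)*f\|_2\lesssim\|f\|_2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{trace}
Let $\omega$ range over a family of $O(\ell^n)$ sets with bounded overlap. The following estimates hold uniformly in $k$.
\begin{enumerate}
\item[\rm(1)] $\sum_\omega\int\|\widetilde F(k)\|^2_{\ell,\omega,k}\,dk\lesssim\|F\|_{L^1L^2}^2$.
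\item[\rm(2)] $\sum_\omega\|f\|^2_{\ell,\omega,k}\lesssim\|f\|_\rho^2$ for $1\le\rho\le\rho_*$.
\item[\rm(3)] $\sum_\omega\|f\|^2_{\ell,\omega,k}\lesssim d\|f\|_2^2$ if $f$ is supported in a slab of thickness $d\ge1$ and every $\omega$ lies within distance $1/2$ of its unit normal.
\item[\rm(4)] $\|f\|_{\ell,\omega,k}\lesssim\alpha^{(n-1)/2}\|f\|_1$ if $\alpha\ge1/\ell$ and $\omega$ has diameter at most $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Minkowski's inequality in $t$, and (4) from $\int W_{\ell,\omega}\,d\xi\lesssim\alpha^{n-1}$. In (2) and (3) the negligible term is harmless, and the main term is an average of integrals over spheres of radius comparable to $|k|$. Hence (2) is the Stein--Tomas theorem \cite{Tom}; rescaling produces a non-negative power of $|k|$, which $\la k\ra^{-N}$ absorbs. In (3) the relevant part of each sphere is a graph over the hyperplane parallel to the slab. We use Plancherel's theorem in this hyperplane and the Cauchy--Schwarz inequality across it.
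\end{proof}

\subsection{Estimates for one scattering}

\begin{lemma}\label{step}
Let $K$ have length $\ell$. If $a,b\in[0,n/2]$ and $\max\{a-b,0\}\le n/r\le a+b$, then for every function $U(x)$,
\[
\|UKF\|_{L^1L^{[a]}}\lesssim \ell^{\,1+a-\frac{\min\{a,b\}}n-\frac nr}\,\|U\|_r\|F\|_{L^1L^{[b]}} .
\]
\end{lemma}

\begin{proof}
By \eqref{K2} we have $\|KF\|_{L^1L^2}\lesssim\ell\|F\|_{L^1L^2}$. This gives the cases $(a,b,r)=(0,0,\infty)$ and $(n/2,0,2)$. For $b=n/2$ it suffices to consider a point source at $y$, and
\begin{align*}
\|U(x)K(t,x-y)\|_{L^1L^1}&\lesssim\ell^{-\frac{n-1}2}\|U\|_{L^1(B(y,2\ell))},\\
\|U(x)K(t,x-y)\|_{L^1L^2}&\lesssim\ell^{1-\frac n2}\|U\|_{L^2(B(y,2\ell))}.
\end{align*}
H\"older's inequality on the ball gives the cases $(n/2,n/2,r)$ with $r\ge1$ and $(0,n/2,r)$ with $r\ge2$. We interpolate separately in the regions $a\le b$ and $a\ge b$.
\end{proof}

The next lemma gives a gain when a wave changes direction.

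\begin{lemma}\label{flux}
Let $e$ be a unit vector, $c\in\R$ and $\alpha>0$. Let $\omega,\omega'\subset\mathbb S^{n-1}$ satisfy $\vartheta\cdot e\ge c+\alpha$ on $\omega$ and $\vartheta\cdot e\le c-\alpha$ on $\omega'$. If $u\in L^2$ has compact support in $\R_+\omega$, then
\[
\int_{\R_+\omega'}\Big|\int e^{i(|\xi||z|-z\cdot\xi)}u(z)\,dz\Big|^2d\xi\lesssim\alpha^{-2}\|u\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $v(t,z)=\int e^{i(t|\xi|-z\cdot\xi)}a(\xi)\,d\xi$ and $Sa(z)=v(|z|,z)$. Then $\frac12|\nabla Sa|^2$ is the density of the energy flux of the free wave $v$ through the cone $t=|z|$. The flux is at most the energy, so $\|\nabla Sa\|_2\lesssim\||\xi|a\|_2$.

Suppose that $a$ has compact support in $\R_+\omega'$, and put $a_s=|\xi|^{-1}e^{-s(c-e\cdot\xi/|\xi|)}a$. For $z\in\R_+\omega$, integration in $s$ shows that
\[
iSa(z)=\int_0^\infty e^{-s(e\cdot z/|z|-c)}\,(e\cdot\nabla Sa_s)(z)\,ds .
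\]
Hence $\|Sa\|_{L^2(\R_+\omega)}\lesssim\int_0^\infty e^{-2s\alpha}ds\,\|a\|_2$, which is the dual form of the assertion.
\end{proof}

\section{Estimates for chains of scatterings}\label{sec:chain}

Let $K_0,\dots,K_m$ be wave kernels of lengths $\ell_0,\dots,\ell_m$, and let $L=\max_j\ell_j$. Let $h$ be supported in $[1/2,2]$ with $|h|\le1$. We study the form
\[
\Lambda=\int h(k)\widetilde\varphi(k)^2\big\la\widetilde K_m(k)U_m\cdots\widetilde K_1(k)U_1\widetilde K_0(k)f,g\big\ra\,dk .
\]
Its size will be measured by
\[
\mm=L^{-\frac{n-1}2}\sup_{|t|\le10(m+1)L}|\mu(t)|,\qquad\text{where}\quad \mu(t)=\int e^{ikt}h(k)\,dk .
\]

\begin{theorem}\label{chain}
Let $1<\nu<\nu_n$. There are $\delta,\varepsilon,C>0$ and $r$ with $2-1/n<n/r<2$ such that, for all $m\ge0$,
\begin{equation}\label{chainest}
|\Lambda|\le C^{m+1}\,\mm^{2\nu/n}\Big(\frac{\ell_0\cdots\ell_m}{L}\Big)^{-\varepsilon}\|f\|_{[\nu]}\|g\|_{[\nu]}\prod_{j=1}^m\|U_j\|_r .
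\end{equation}
\end{theorem}

We deduce this from a critical estimate with a small loss.

\begin{proposition}\label{critical}
For every small $\delta$, \eqref{chainest} holds with $\nu=\nu_n$, $r=n/2$ and $\varepsilon=-10\delta$.
\end{proposition}

\subsection{The two sides of the longest kernel}

Choose $j$ with $\ell_j=L$ and write $K^L=K_j$. Then
\begin{equation}\label{twosides}
\Lambda=\int\mu(t)\Theta(t)\,dt,\qquad
\Theta(t)=\int K^L(t-s-s',z'-z)\Phi_1(s,z)\Phi_2(s',z')\,ds\,dz\,ds'dz' .
\end{equation}
Here $\Phi_1=U_jK_{j-1}\cdots U_1K_0(\varphi\otimes f)$, and $\Phi_2$ is built in the same way from $g$ and the reflections of $K_m,\dots,K_{j+1}$. We call $\Phi_1$ and $\Phi_2$ the two \emph{sides}. The function $\Theta$, and every piece of it considered below, is supported in $|t|\le10(m+1)L$.

By \eqref{K2}, Lemma \ref{trace}(1) and the bound $\int|K^L|\,dt\lesssim L^{-(n-1)/2}$, we have
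\begin{equation}\label{plain}
|\Lambda|\lesssim\mm^{2a/n}\|\Phi_1\|_{L^1L^{[a]}}\|\Phi_2\|_{L^1L^{[a]}}
\end{equation}
for $a=0$ and $a=n/2$, and hence for all $a$ in between.

\begin{proof}[Proof of Theorem \ref{chain}, assuming Proposition \ref{critical}]
Apply \eqref{plain} and Lemma \ref{step} with $a=b=1$ and $n/r=2-\frac1{2n}$. This gives \eqref{chainest} with $\nu=1$ and $\varepsilon=\frac1{2n}$. Interpolate with Proposition \ref{critical}, taking $\delta$ small in terms of $\nu_n-\nu$.
\end{proof}

In the rest of this section $\nu=\nu_n$ and $\theta=2\nu/n$. We normalize $\|f\|_{[\nu]}=\|g\|_{[\nu]}=\|U_j\|_{n/2}=1$ and allow implicit constants of size $C^{m+1}$.

A side that contains no kernel is bounded in $L^1L^{[\nu]}$. Any other side has the form $\Phi=UKF$. We denote by $\sigma\le L$ the length of its last kernel $K$. For the lengths of the kernels inside $F$ we write
\[
P=\text{their product},\qquad \ell_*=\text{their maximum},\qquad \tau=1+3\cdot\text{their sum},
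\]
with $P=\ell_*=\tau=1$ if there are none. Then $\tau\lesssim\ell_*\le P$. The function $F$ is supported in $|t|\le\tau$, and its value at $x$ depends only on the datum in the ball $B(x,\tau)$.

\begin{lemma}\label{easy}
We have $\|\Phi\|_{L^1L^{[\nu]}}\lesssim1$ unless
\begin{equation}\label{hard}
n=4\ \text{ and }\ P<\sigma,\qquad\text{or}\qquad n\ge5\ \text{ and }\ \ell_*^{\nu+1}/\sigma\le P<\sigma^\nu .
\end{equation}
\end{lemma}

\begin{proof}
We apply Lemma \ref{step} repeatedly with $r=n/2$. A kernel of length $\ell$ that takes the index $b$ to the index $a$ costs $\ell^{a-1-\min\{a,b\}/n}$. If $n=3$, we keep all indices equal to $3/2$, at no cost.

Let $n\ge4$. The indices $\nu,1,\dots,1,\nu$ give the bound $(\sigma^{n(\nu-1)-1}/P)^{1/n}$. Here $n(\nu-1)-1$ equals $1$ if $n=4$ and $\nu$ if $n\ge5$.

It remains to treat the case $n\ge5$, $P<\sigma^\nu$ and $P\sigma<\ell_*^{\nu+1}$. Write $P=\ell_*P'$. Then $\sigma\le P'\sigma<\ell_*^\nu$, and so $P'<\sigma^{\nu-1/\nu}\le\sigma$. We use the index $2-\nu$ just after the kernel of length $\ell_*$, and the index $\nu$ everywhere else. That kernel costs $\ell_*^{-3/n}$. The next one has length $\ell\le\sigma$ and costs $\ell^{(2\nu-1)/n}$. Each of the others costs $\ell^{1/n}$. The $n$th power of the total cost is at most
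\[
\ell_*^{-3}P'\sigma\cdot\sigma^{2\nu-2}\le\ell_*^{\nu-3}\sigma^{2\nu-2}\le\sigma^{(2\nu-3)(\nu+1)/\nu}\le1 .\qedhere
\]
\end{proof}

If neither side satisfies \eqref{hard}, Proposition \ref{critical} follows from \eqref{plain}. This covers $n=3$, so from now on $n\ge4$.

\subsection{Decomposition by angle and position}

Consider a side $UKF$ that satisfies \eqref{hard}. Let $\vartheta$ be the direction of the spatial argument of $K$. Let $\vartheta'$ be the direction in which the longest kernel leaves this side, namely that of $z'-z$ for side $1$ and of $z-z'$ for side $2$.

We insert a smooth dyadic partition of unity in $|\vartheta-\vartheta'|$. Its scales $\alpha$ lie in $[\sigma^{-1/2+\delta},1]$, and the smallest scale includes all smaller angles. We localize further to products of caps of radius $\alpha/100$, and separate the variables by Fourier series with rapidly decreasing coefficients. At the cost of a factor $\sigma^\delta$, it then suffices to treat one $\alpha$ and one cutoff of the form
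\[
\sum_\omega\chi_\omega(\vartheta)\chi'_\omega(\vartheta').
\]
Here $\chi_\omega$ and $\chi_\omega'$ are bump functions adapted to caps $\omega$ and $\omega'$ of radius $\alpha/100$. Both families of caps have bounded overlap. The centres of $\omega$ and $\omega'$ are at distance at most $3\alpha$, and at least $\alpha/3$ unless $\alpha$ is the smallest scale. Up to constants, $K^\omega=\chi_\omega K$ and $\chi'_\omega K^L$ are again wave kernels. We set
\[
D=\alpha\sigma,\qquad E=\alpha^2\sigma,\qquad\text{so that}\quad \sigma^{2\delta}\le E\le D\le\sigma .
\]
A scattering by the angle $\alpha$ displaces a wave sideways by $O(D)$ and delays it by $O(E)$.

We shall use Lemma \ref{flux} in the following form. Let $G(t,z)=u(z)\varphi(t-|z-y|)$, where $u$ is supported in a subset of $y+\R_+\omega$ of diameter $O(\sigma)$. Then, uniformly in $\kappa\in\R$,
\begin{equation}\label{flux2}
\int_{\pm\xi\in\R_+(2\omega')}|\widehat G(\pm|\xi|+\kappa,\xi)|^2d\xi\lesssim\sigma^{2\delta}\alpha^{-2}\|u\|_2^2 ,
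\end{equation}
where $2\omega'$ is the doubled cap. For separated caps this is Lemma \ref{flux}, applied to $e^{i\kappa|z-y|}u$ or its conjugate. At the smallest scale it follows from $\|G\|_{L^1L^2}^2\lesssim\sigma\|u\|_2^2$. The estimate remains true if $(\omega,\omega')$ is replaced by $(-\omega',-\omega)$.

Next we localize in space. Let $\beta\in[\alpha,1]$ be a parameter. Assign each $\omega$ to one cap $\Omega\supset\omega$ from a boundedly overlapping family of caps of radius $\beta/10$; below, $\omega\subset\Omega$ refers to this assignment. For each $\Omega$, tile $\R^n$ by \emph{plates} $\pi$ of thickness $\beta D$ in the direction of the centre of $\Omega$ and of width $D$ in the other directions. Also tile $\R^n$ by cubes $A$ of side $D$, and write $\pi\sim A$ if the centre of $\pi$ lies in $A$.

\begin{definition}
A \emph{cell side} is given by $U$ and a family $\bF=(F_{\Omega,\pi})$, where $F_{\Omega,\pi}$ is supported in $[-\beta D,\beta D]\times\pi$. It enters \eqref{twosides} as follows: replace $\Phi$ by
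\[
\Phi_\omega=\sum_\pi\Phi_{\omega,\pi},\qquad \Phi_{\omega,\pi}=UK^\omega F_{\Omega,\pi}\quad(\omega\subset\Omega),
\]
multiply $K^L$ by $\chi'_\omega$, and sum over $\omega$. A side given by a single function $\Phi$ is called \emph{plain}. For a norm $Y$ we put
\[
\|\bF\|_{\ell^{a,b}(Y)}=\Big\|\,\|F_{\Omega,\pi}\|_Y\Big\|_{\ell^a_A\,\ell^b_\Omega\,\ell^a_{\pi\sim A}} .
\]
\end{definition}

For $\pi\sim A$, the function $\Phi_{\omega,\pi}$ is supported in $|t|\lesssim\sigma$ and in a tube $Z(A,\omega)$. This tube has diameter $O(\sigma)$ and measure $O(\sigma D^{n-1})$. For fixed $A$ the tubes have bounded overlap.

\subsection{An energy estimate and a decay estimate}

In this subsection each side may be plain or a cell side, and the subscripts $1,2$ refer to the two sides.

\begin{lemma}\label{energy}
We have $|\Lambda|\lesssim\mathcal A_1\mathcal A_2$. Here $\mathcal A=\|\Phi\|_{L^1L^2}$ for a plain side. For a cell side, $\mathcal A$ may be taken to be either of
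\[
\sigma\|U\|_\infty\|\bF\|_{\ell^{2,2}(L^1L^2)},\qquad
\sigma^{\delta-\frac{n-1}2}\alpha^{-1}\|U\|_2\|\bF\|_{\ell^{2,\infty}(L^1L^1)} .
\]
\end{lemma}

\begin{proof}
Apply the first bound in \eqref{K2} to the longest kernel with its angular cutoffs. Then use the Cauchy--Schwarz inequality in $k\in[1/2,2]$ and in the caps. This gives $|\Lambda|\lesssim e_1e_2$, where $e\lesssim\|\Phi\|_{L^1L^2}$ for a plain side by Lemma \ref{trace}(1). For a cell side we sum over the caps of the other side and write $k=|\xi|+\kappa$, which gives
\[
e^2\lesssim\sup_\kappa\sum_\omega\Big(\|T_\omega\Phi_\omega\|_2^2+\|\Phi_\omega\|^2_{L^2L^2}\Big),\qquad
T_\omega\Phi=\psi_\omega(-i\nabla)\int e^{it(|\nabla|+\kappa)}\Phi(t)\,dt .
\]
Here $\psi_\omega$ is a bump function adapted to $\{\xi\in\R_+(2\omega'):|\xi|\sim1\}$.

We claim that different plates are almost orthogonal. Let $c_\omega$ be the centre of $\omega$, and let $\pi_0$ be the translate of $\pi$ centred at $0$. The function $\Phi_{\omega,\pi}(t)$ is supported in $tc_\omega+C\pi$, where $C\pi$ is a concentric dilate. For $|t|\lesssim\sigma$, the kernel of $\psi_\omega(-i\nabla)e^{it|\nabla|}$ has $L^1$ norm $O(\sigma^{-N})$ outside $-tc_\omega+C\pi_0$. Indeed, each integration by parts there gains at least $1/E\le\sigma^{-2\delta}$. So $T_\omega\Phi_{\omega,\pi}$ is supported in $2C\pi$ up to this tail, and
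\[
e^2\lesssim\sup_\kappa\sum_{\omega,\pi}\Big(\|T_\omega\Phi_{\omega,\pi}\|_2^2+\|\Phi_{\omega,\pi}\|^2_{L^2L^2}\Big).
\]

Each summand is $O(\sigma\|\Phi_{\omega,\pi}\|_{L^2L^2}^2)$. By \eqref{K2} and Lemma \ref{trace}(1),
\[
\sum_{\omega\subset\Omega}\|K^\omega F_{\Omega,\pi}\|^2_{L^2L^2}\lesssim\sigma\|F_{\Omega,\pi}\|_{L^1L^2}^2 .
\]
This proves the first bound. For the second, regard $F_{\Omega,\pi}$ as a superposition of point sources and apply \eqref{flux2}. For $\pi\sim A$ the summand is then bounded by a constant times
\[
\sigma^{2\delta-(n-1)}\alpha^{-2}\|U\|^2_{L^2(Z(A,\omega))}\|F_{\Omega,\pi}\|_{L^1L^1}^2 .
\]
We sum over $\pi\sim A$, then over $\omega$ using the bounded overlap of the tubes, and then over $A$.
\end{proof}

We now fix parameters $w$, $q$, $r_1$ and $\rho_0$ by
\[
(w,q)=\begin{cases}(2/n,\ n+1),&n\ge5,\\ (1/4,\ \infty),&n=4,\end{cases}\qquad
\frac1{r_1}=\frac12-\frac1q,\qquad (1-\theta)\Big(\frac1{\rho_0}-\frac12\Big)=\frac w2 .
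\]
They satisfy $w\le1-\theta$ and $w/2+\theta/r_1=2/n$. Let $E_0$ be the largest value of $E$ among the cell sides. For a function attached to the cap $\Omega$ we define
\[
\|F\|_{\mathcal N}=\sup_k\Big\|\,\|\widetilde F(k)\|_{\sigma,\omega,k}\Big\|_{\ell^q(\omega\subset\Omega)} .
\]

\begin{lemma}\label{decay}
We have $|\Lambda|\lesssim\mm\,\mathcal B_1\mathcal B_2$. Here $\mathcal B=\|\Phi\|_{L^1L^1}$ for a plain side, and for a cell side
\[
\mathcal B=\sigma^{\frac12+\delta}(\sigma D^{n-1})^{\frac1q}\max\{1,\beta D/E_0\}^{\frac12}\,\|U\|_{r_1}\|\bF\|_{\ell^{1,q}(\mathcal N)} .
\]
If $\beta D\ge\min\{D,E_0\}$, then $\ell^{1,q}$ may be replaced by $\ell^{1,\infty}$.
\end{lemma}

\begin{proof}
We estimate $\|\Theta\|_{L^1}$. Suppose first that both sides are cell sides, numbered so that $E_1=E_0$. Fix cubes $A_1$ and $A_2$. Let $e_0$ be the direction from the centre of $A_1$ to that of $A_2$, chosen arbitrarily if the centres coincide.

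\emph{Step 1: geometry.} The plates $\pi_i\sim A_i$ and the caps $\omega_i$ contribute to $\Theta$ through broken paths $y\to z\to z'\to x$ with $y\in\pi_1$ and $x\in\pi_2$. Let $e$ be the direction of $z'-z$. The first and last segments make angles $O(\alpha_1)$ and $O(\alpha_2)$ with $e$. Hence $x-y=se+O(D_1+D_2)$ for some $s\ge L/2$. Since $D_i^2=E_i\sigma_i\le E_0L$, it follows that
\[
|e-e_0|\lesssim\gamma:=(E_0/L)^{1/2},\qquad\text{where}\quad \gamma\le\alpha_1\ \text{ and }\ \gamma D_i\le E_0 .
\]
This has the following consequences.
\begin{enumerate}
\item[(i)] Only $O(1)$ caps $\omega_1$ contribute. If $\beta_2D_2\ge\min\{D_2,E_0\}$, then $\beta_2\ge\gamma$, so only $O(1)$ caps $\Omega_2$ contribute.
\item[(ii)] The length of the path is $e_0\cdot(x-y)+O(E_0)$. Moreover $e_0\cdot y$ varies by $O(\beta_1D_1+E_0)$ on $\pi_1$, and similarly for $x$. So the contribution of a pair of plates to $\Theta$ is supported in an interval of length $O(\bar E)$, where $\bar E=\max_i\beta_iD_i\ge E_0$.
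\end{enumerate}
We also note that, given $A_2$ and $\omega_2$, the point $z$ lies in a tube $Z'(\omega_2)$ of width $O(\alpha_2L)$. Its axis is the part between distances $L/2$ and $4L$ of the ray from $A_2$ in the direction $\omega_2$. These tubes have bounded overlap.

\emph{Step 2: one pair of plates.} Fix $\omega_1$, $\pi_1$, $\Omega_2$ and $\pi_2$. Let $F_1,F_2$ be the corresponding members of the two families, and let $\Theta'$ be their contribution to $\Theta$, summed over $\omega_2\subset\Omega_2$. Put $Z_1=Z(A_1,\omega_1)$ and $Z(\omega_2)=Z(A_2,\omega_2)$. Let $K^L_{\omega_2}$ be the longest kernel with both cutoffs. Then
\[
\widetilde{\Theta'}(k)=\sum_{\omega_2\subset\Omega_2}\big\la U_2v_{\omega_2}(k),\widetilde{K_2^{\omega_2}}(k)\widetilde F_2(k)\big\ra,\qquad
v_{\omega_2}(k)=\widetilde{K^L_{\omega_2}}(k)\,U_1\widetilde{K_1^{\omega_1}}(k)\widetilde F_1(k).
\]
Fix $z'\in Z(\omega_2)$, and let $G(t,z)=\one_{Z_1}(z)U_1(z)K^L_{\omega_2}(t,z'-z)$. By \eqref{K2},
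\[
|v_{\omega_2}(k,z')|\lesssim\|F_1\|_{\mathcal N}\|\widetilde G(k)\|_{\sigma_1,-\omega_1,k}.
\]
The function $G$ is supported in $z'-\R_+\omega_1'$ and in $Z'(\omega_2)$. Integrating \eqref{flux2} in $\kappa$ therefore gives
\begin{equation}\label{oneside}
\|v_{\omega_2}(\cdot,z')\|_{L^2_k}\lesssim\sigma_1^\delta\alpha_1^{-1}L^{-\frac{n-1}2}\|U_1\|_{L^2(Z_1\cap Z'(\omega_2))}\|F_1\|_{\mathcal N}.
\end{equation}
In the formula for $\widetilde{\Theta'}$ we apply the Cauchy--Schwarz inequality in $z'$, the second bound in \eqref{K2}, and H\"older's inequality in $\omega_2$. Since $q'\le2$, Minkowski's inequality then gives
\[
\|\widetilde{\Theta'}\|_{L^2}\lesssim\sigma_2^{1/2}\|F_2\|_{\mathcal N}\,\Big\|\,\|U_2v_{\omega_2}\|_{L^2(\R\times Z(\omega_2))}\Big\|_{\ell^{q'}(\omega_2\subset\Omega_2)} .
\]
By (ii) we have $\|\Theta'\|_{L^1}\lesssim\bar E^{1/2}\|\widetilde{\Theta'}\|_{L^2}$. Using \eqref{oneside} and $\alpha_1^{-1}=(\sigma_1/E_0)^{1/2}$, we obtain
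\[
\|\Theta'\|_{L^1}\lesssim\sigma_1^\delta L^{-\frac{n-1}2}\Big(\frac{\sigma_1\sigma_2\bar E}{E_0}\Big)^{\frac12}\|F_1\|_{\mathcal N}\|F_2\|_{\mathcal N}\,\|d_{\omega_2}\|_{\ell^{q'}(\omega_2\subset\Omega_2)},
\]
where $d_{\omega_2}=\|U_1\|_{L^2(Z_1\cap Z'(\omega_2))}\|U_2\|_{L^2(Z(\omega_2))}$.

\emph{Step 3: summation.} We have $1/q'=1/2+1/r_1$, and both families of tubes have bounded overlap. So H\"older's inequality, over all $\omega_2$ and then on the tubes, gives
\[
\|d_{\omega_2}\|_{\ell^{q'}}\lesssim\prod_{i=1,2}(\sigma_iD_i^{n-1})^{1/q}\|U_i\|_{r_1}.
\]
We sum over $\pi_1$ and $\pi_2$, then over $\Omega_2$ by H\"older's inequality, then over $\omega_1$ by (i), and finally over $A_1$ and $A_2$. This proves the lemma for two cell sides, including the last assertion.

If side $2$ is plain, we regard it as a superposition of point sources. For a source at $z'$, Step 1 applies with $x=z'$ and $D_2=0$, and the result follows directly from \eqref{oneside}. The case of two plain sides is \eqref{plain}.
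\end{proof}

We interpolate the three estimates, with weight $\theta$ on Lemma \ref{decay}, weight $w$ on the second bound of Lemma \ref{energy}, and weight $1-\theta-w$ on the first. Apart from $\sigma^\delta$, the powers of $\sigma$ and $\alpha$ combine to
\[
\sigma^{1-\theta-w}\big(\sigma^{-\frac{n-1}2}\alpha^{-1}\big)^w\big(\sigma^{\frac12}(\sigma^n\alpha^{n-1})^{\frac1q}\big)^\theta
=\begin{cases}1,&n\ge5,\\ \alpha^{-1/4},&n=4.\end{cases}
\]
This identity is where the value of $\nu_n$ comes from. Denote its right-hand side by $\varkappa$.

For each cell side, choose a Banach norm $Y_1$ with $\|\cdot\|_{\mathcal N}\lesssim c\|\cdot\|_{Y_1}$. Let $Y=[L^1L^{\rho_0},Y_1]_\theta$, formed from functions supported in the given cell. By Appendix \ref{app},
\begin{equation}\label{interp}
|\Lambda|\lesssim\mm^\theta\,\mathcal C_1\mathcal C_2 ,
\end{equation}
where $\mathcal C=\|\Phi\|_{L^1L^{[\nu]}}$ for a plain side, and for a cell side
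\begin{equation}\label{C}
\mathcal C=\sigma^\delta\varkappa\,c^\theta\max\{1,\beta D/E_0\}^{\theta/2}\,\|U\|_{n/2}\|\bF\|_{\ell^{[\nu],\bar q}(Y)} .
\end{equation}
In general $1/\bar q=1/2-2/n$. If $\beta D\ge\min\{D,E_0\}$, we may take $1/\bar q=(1-\theta)/\rho_0'$.

We shall take for $Y_1$ either $L^1L^\rho$ or the weaker norm $\|F\|_{\mathcal M^\rho}=\sup_k\|\widetilde F(k)\|_\rho$. By Lemma \ref{trace} and the Riesz--Thorin theorem, the following values of $c$ are then admissible:
\begin{equation}\label{cvalues}
\begin{array}{lll}
n\ge5:\quad& c=1\ \text{ for }\rho=\rho_*,\qquad& c=(\beta D)^{1/2}\ \text{ for }\rho=2;\\[2pt]
n=4:& c=\alpha^{2/3}\ \text{ for }\rho=6/5,\qquad& c=\alpha^{1/2}(\beta D)^{1/3}\ \text{ for }\rho=3/2.
\end{array}
\end{equation}

\subsection{Proof of Proposition \ref{critical}}

We first turn a side satisfying \eqref{hard} into a cell side. For each $\Omega$, take a smooth cutoff that equals $1$ on
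\[
\{\xi:\ \pm\xi\in\R_+\Omega,\ \sigma^{-\delta}/2\le|\xi|\le2\sigma^\delta\}
\]
and is a sum of bump functions adapted to the dyadic pieces of this set. Truncate its kernel to the plate $\pi_0$, and let $Q_\Omega$ be the resulting convolution operator. Since $\beta D\ge\sigma^{2\delta}$, the truncation changes the symbol by $O(\sigma^{-N})$. The kernel has $L^1$ norm $O(\sigma^\delta)$, and the symbols are square summable in $\Omega$. Interpolating between $\rho=1$ and $\rho=2$, we get
\begin{equation}\label{sectors}
\big\|(\one_\pi Q_\Omega u)\big\|_{\ell^{\rho,\rho'}(L^\rho)}\lesssim\sigma^\delta\|u\|_\rho,\qquad1\le\rho\le2 .
\end{equation}
We set $F_{\Omega,\pi}=\one_\pi Q_\Omega F$.

Replacing $F$ by $Q_\Omega F$ causes a harmless error. By Lemma \ref{mult}, the kernel of $K^\omega(1-Q_\Omega)$ is $O(\sigma^{-N/2})$, and it is supported in $|t|+|x|\lesssim\sigma$. Lemma \ref{step} and \eqref{hard} give $\|F\|_{L^1L^{[\nu]}}\lesssim P\le\sigma^2$. So the error is a sum of $O(\sigma^n)$ plain sides of norm $O(\sigma^{-n})$ in $L^1L^{[\nu]}$, each with its own longest kernel $\chi'_\omega K^L$. By induction on the number of sides that are not plain, all terms containing an error are acceptable.

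In view of \eqref{interp}, it remains to choose $\beta$ and $Y_1$ on each side so that $\mathcal C\lesssim\sigma^{2\delta}$. There are three cases.

\medskip\noindent\emph{Case 1: $\tau\le\min\{D,E_0\}$.}
Take $\beta D=\min\{D,E_0\}$ and $Y_1=\mathcal M^{\rho_1}$, where $\rho_1=\rho_*$ if $n\ge5$ and $\rho_1=6/5$ if $n=4$. In both cases
\[
\theta\Big(\frac1{\rho_1}-\frac12\Big)=\frac{\theta-w}2,\qquad \frac{1-\theta}{\rho_0}+\frac\theta{\rho_1}=\frac1{[\nu]} .
\]
Let $U'K'$ be one of the factors in $F$, and let $\ell$ be the length of $K'$. Lemma \ref{step}, \eqref{K2} and Lemma \ref{trace}(2) give
\begin{align}
\|U'K'\|_{L^1L^{\rho_0}\to L^1L^{\rho_0}}&\lesssim\ell^{\,1+(n-1)(\frac1{\rho_0}-\frac12)-\frac n{s_0}}\|U'\|_{s_0},&0\le\frac{1-\theta}{s_0}&\le w,\label{in0}\\
\|U'K'\|_{\mathcal M^{\rho_1}\to\mathcal M^{\rho_1}}&\lesssim\ell^{1/2}\|U'\|_{s_1},&\frac1{s_1}&=\frac1{\rho_1}-\frac12 .\label{in1}
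\end{align}
We choose $s_0$ so that $(1-\theta)/s_0+\theta/s_1=2/n$. This is allowed because $\theta-w\le4/n\le\theta+w$.

By \eqref{in0}, \eqref{sectors} and Minkowski's inequality, the map from the datum to $\bF$ is bounded from $L^{\rho_0}$ to $\ell^{\rho_0,\rho_0'}(L^1L^{\rho_0})$. Since $\tau\le\beta D$, the function $F_{\Omega,\pi}$ is supported in its cell and depends only on the datum in $C\pi$. So by \eqref{in1} the same map is bounded from $L^{\rho_1}$ to $\ell^{\rho_1,\infty}(\mathcal M^{\rho_1})$.

We interpolate in the datum and in the potentials. The target is exactly the space in \eqref{C}, with $1/\bar q=(1-\theta)/\rho_0'$. Each length $\ell$ occurs with the exponent
\[
1-\theta+\frac{(n-1)w}2-2+\frac{n(\theta-w)}2+\frac\theta2=\frac{(n-1)\theta-w}2-1=0 .
\]
Thus $\|\bF\|_{\ell^{[\nu],\bar q}(Y)}\lesssim\sigma^\delta$. Also $\beta D\le E_0$, and $\varkappa c^\theta\le1$ by \eqref{cvalues}. This settles the case.

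\medskip\noindent\emph{Case 2: $n\ge5$ and $E_0<\tau\le\min\{D,E^2\}$.}
Take $\beta D=\tau$ and $Y_1=\mathcal M^2$, so that $c=\tau^{1/2}$. We argue as in Case 1, with one change for the kernel of length $\ell_*$ and the kernels that follow it in $F$. For these we take $s_1=\infty$ and $(1-\theta)/s_0=2/n$, and we replace \eqref{in1} by
\[
\|U'K'\|_{\mathcal M^{\rho_*}\to\mathcal M^2}\lesssim\ell_*^{1/2}\|U'\|_\infty
\qquad\text{and}\qquad
\|U'K'\|_{\mathcal M^2\to\mathcal M^2}\lesssim\ell\|U'\|_\infty ,
\]
respectively. After interpolation the former costs $\ell_*^{-\theta/2-1/n}$, and each of the latter costs $\ell^{-1/n}$. Since $\tau\lesssim\ell_*$ and $E_0\ge E\ge\tau^{1/2}$,
\[
\sigma^{-2\delta}\mathcal C\lesssim\tau^{\theta/2}(\tau/E_0)^{\theta/2}\ell_*^{-\theta/2-1/n}\lesssim\tau^{\theta/4-1/n}\le1 .
\]

\medskip\noindent\emph{Case 3: all other values of $\tau$.}
Now $\tau>E$, so $F$ contains at least one kernel. If $n\ge5$, we also have $\tau>\min\{D,E^2\}$. Take $\beta=\alpha$, so that $\beta D=E\le E_0$. Take $Y_1=L^1L^2$ if $n\ge5$ and $Y_1=L^1L^{3/2}$ if $n=4$. In both cases $Y=L^1L^{[1]}$.

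We cut $F$ into unit time intervals and translate each of them to $[0,1]$. This only translates $\mu$. Since $\bar q\ge[1]'$, the sum over the intervals of the norms of $\bF$ in \eqref{C} is at most $S([\nu])$, where
\[
S(a)=\int\big\|(\one_\pi Q_\Omega F(t))\big\|_{\ell^{a,[1]'}(L^{[1]})}\,dt .
\]
Let $u$ denote the datum. Lemma \ref{step} with $a=b=1$, together with \eqref{sectors}, gives
\[
S([1])\lesssim\sigma^\delta P^{-1/n}\|u\|_{[1]}.
\]
Using $b=n/2$ for the first kernel, we get the same bound with $\|u\|_1$.

Suppose that $u$ is supported in a unit cube. Then $O(\max\{1,\tau/D\}^n)$ cubes $A$ are involved, and $O(\min\{\tau,D\}/E)$ plates for each $A$ and $\Omega$. The product of these numbers is $O(M)$, where
\[
M=(\tau/E)\max\{1,\tau/D\}^{n-1}.
\]
H\"older's inequality gives $S(1)\lesssim\sigma^\delta P^{-1/n}M^{1-1/[1]}\|u\|_1$, and the triangle inequality extends this to all $u\in L^1$. By interpolation,
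\[
S([\nu])\lesssim\sigma^\delta P^{-1/n}M^{(\nu-1)/n}\|u\|_{[\nu]} .
\]

If $n\ge5$, then $(n-1)(\nu-1)=2$ and $D^2=E\sigma$. So by \eqref{cvalues},
\[
(\sigma^{-2\delta}\mathcal C)^n\lesssim E^\nu P^{-1}M^{\nu-1}=P^{-1}\max\{E\tau^{\nu-1},\ \tau^{\nu+1}/\sigma\}.
\]
When $\tau>D$ the second entry is the larger one, and it is $O(P)$ by \eqref{hard}. Otherwise $E<\tau^{1/2}$, and the maximum is at most $\tau^{\nu-1/2}\le\tau\lesssim P$. If $n=4$, then
\[
(\sigma^{-2\delta}\mathcal C)^8\lesssim\alpha E^2P^{-2}M=P^{-2}\max\{\alpha E\tau,\ \tau^4/\sigma^2\}\lesssim1,
\]
because $E<\tau\lesssim P<\sigma$. This completes the proof of Proposition \ref{critical}. \qed

\section{Dispersive estimates}\label{sec:disp}

We now prove Theorem \ref{main}. By interpolation with the $L^2$ bound we may assume $1<\nu<\nu_n$. Then $\frac{2n}{n+3}<p'<[1]$. Let $r>n/2$ be given by Theorem \ref{chain}.

We use the following results of \cite[Corollary 1.5, Proposition 3.1, Lemma 3.7]{Miz}, restated by duality and real interpolation. Under \eqref{reg}, $H$ has finitely many eigenvalues, all negative, and its spectrum in $[0,\infty)$ is absolutely continuous. For $\zeta>0$ the boundary values $R(\zeta\pm i0)$ exist as bounded operators from $L^{[1]}$ to $L^{[1]'}$. The identity $R(z)=R_0(z)(I+VR_0(z))^{-1}$ holds for non-real $z$ and for these boundary values. Finally,
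\begin{equation}\label{Miz}
\sup_{\lambda>0}\|(I+VR_0(i\lambda^2))^{-1}\|_{L^\rho\to L^\rho}<\infty,\qquad\frac{2n}{n+3}<\rho<\frac{2n}{n+1}.
\end{equation}

\subsection{Energies of size one}

Let $\one_j$, $j\in\Z^n$, be the indicator functions of the unit cubes. Let $\ell^aL^b$ be the space with norm $\|(\|\one_jf\|_b)_j\|_{\ell^a}$. Fix $\bar r$ with $\max\{[1],n/3\}<\bar r<n/2$, and put
\[
X=\ell^{p'}L^{[1]}\subset L^{[1]},\qquad \|V\|_*=\|V\|_{\ell^rL^{\bar r}} .
\]
Splitting $V$ at the height $\|V\|_{L^{n/2,\infty}}$ shows that $\|V\|_*\lesssim\|V\|_{L^{n/2,\infty}}$.

\begin{proposition}\label{unit}
Suppose that $\|V\|_{L^{n/2,\infty}}$ and the norm of $(I+VR_0(i))^{-1}$ on $L^{[1]}$ are at most $C_0$. If $\|V\|_*$ is sufficiently small in terms of $C_0$, then for every $\chi\in C_0^\infty(1/2,2)$,
\begin{equation}\label{unitest}
\Big\|\int e^{-itk^2}\chi(k)R(k^2+i0)\,dk\Big\|_{X\to X^*}\le C(C_0,\chi)\la t\ra^{-\nu},\qquad t\in\R .
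\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: removing the local singularity.} Let $1/4\le k\le3$. Let $\Rw(k)$ be obtained from $R_0(k^2+i0)$ by smoothly cutting off its kernel near the origin, so that it vanishes for $|x|\le1$. By the asymptotics of Hankel functions, this kernel is $e^{ik|x|}a(k,|x|)$, where $a$ and its $k$-derivatives are symbols of order $-(n-1)/2$.

Let $\eta$ be a radial Fourier multiplier with symbol in $C_0^\infty$, equal to $1$ for $|\xi|\le4$. Write
\[
R_0(k^2+i0)=\Rs(k)+\eta\Rw(k)\eta .
\]
Then $\Rs(k)-R_0(i)$ has a symbol of order $-4$. So its kernel and the $k$-derivatives of its kernel are $O(|x|^{3-n}\la x\ra^{-N})$.

Let $\mathcal Q$ be the algebra of operators $T$ on $L^{[1]}$ with $\|\one_jT\one_{j'}\|\lesssim\la j-j'\ra^{-N}$. We claim that $(I+VR_0(i))^{-1}\in\mathcal Q$, and we use the argument of Combes and Thomas \cite{CT}. Let $\phi$ be bounded, with small Lipschitz constant $c$. The kernel of $e^\phi R_0(i)e^{-\phi}-R_0(i)$ is $O(c|x-y|^{2-n})$. By the Hardy--Littlewood--Sobolev and H\"older inequalities in Lorentz spaces, conjugation by $e^\phi$ changes $VR_0(i)$ by $O(cC_0)$ in norm. For small $c$ the conjugated inverse stays bounded. Hence the blocks of the inverse decay exponentially, which proves the claim.

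Since $\bar r>n/3$, the operator $V(\Rs(k)-R_0(i))$ has norm $O(\|V\|_*)$ in $\mathcal Q$. Therefore $J(k)=(I+V\Rs(k))^{-1}$ exists and is a smooth $\mathcal Q$-valued function of $k$, with bounds depending only on $C_0$.

\emph{Step 2: the Born series.} Put $\mathcal V(k)=\eta J(k)V\eta$ and $v(y)=\sum_j\|\one_jV\|_{[1]}\la j-y\ra^{-N/2}$. Then $\|v\|_r\lesssim\|V\|_*$, and
\begin{equation}\label{vertex}
\|V\eta u\|_{[1]}\lesssim\|vu\|_{[1]},\qquad|\partial_k^l\mathcal V(k;x,y)|\lesssim_l\la x-y\ra^{-n-1}v(y).
\end{equation}
Decompose $a(k,|x|)/\widetilde\varphi(k)$ dyadically in $|x|$, cut it off in $k$, and take its Fourier transform in $k$. For $1/2\le k\le2$ this gives
\[
\Rw(k)=C\sum_{\ell=1,2,4,\dots}\int e^{iks}\la s\ra^{-4}\widetilde K_{\ell,s}(k)\,ds ,
\]
where $K_{\ell,s}$ is a wave kernel of length $\ell$.

We apply Lemma \ref{step} with $a=b=1$. With the exponent $n/2$ for the potential, it shows that this series converges in norm from $L^{[1]}$ to $L^{[1]'}$. With the exponent $r$, it shows that $v\Rw(k)$ has norm $O(\|v\|_r)$ on $L^{[1]}$. So $I+VR_0=(I+V\Rs)(I+JV\eta\Rw\eta)$ is inverted by a Neumann series. Since $\Rs J$ is symmetric and $V\Rs J=I-J$, we find
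\begin{equation}\label{Born}
\la R(k^2+i0)f,g\ra=\la\Rs Jf,g\ra+\sum_{m\ge0}(-1)^m\big\la\Rw(\mathcal V\Rw)^m\eta Jf,\eta Jg\big\ra .
\end{equation}
The first term is smooth in $k$, so its contribution to \eqref{unitest} decays rapidly.

\emph{Step 3: reduction to chains.} By \eqref{vertex}, for $1/2\le k\le2$ we can write
\[
\mathcal V(k)=\iint e^{iks}T_yU_{s,y}\,ds\,dy,\qquad\iint\la s\ra^2\|U_{s,y}\|_r\,ds\,dy\lesssim\|V\|_* ,
\]
where $T_y$ is translation by $y$ and $U_{s,y}$ is a multiplication operator. Likewise,
\[
\eta J(k)f=\widetilde\varphi(k)\int e^{iks}f_s\,ds,\qquad\int\la s\ra^2\|f_s\|_{p'}\,ds\lesssim\|f\|_X .
\]
The translations commute with the wave kernels and only shift the potentials, so we move them onto $g$.

We may assume $|\chi|\le1$ and $\|f\|_X=\|g\|_X=1$. The contribution of the $m$th term of \eqref{Born} is then a superposition of sums $\sum_{\ell_0,\dots,\ell_m}\Lambda$ over dyadic lengths. In each of them the data and the potentials are normalized, and
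\[
h(k)=e^{-itk^2+iks}\chi(k).
\]
The superposition, weighted by $\la s\ra^2$, has total mass at most $C^{m+1}\|V\|_*^m$.

\emph{Step 4: summation.} Van der Corput's lemma, and integration by parts when $|t'+s|\le|t|/2$, give
\[
|\mu(t')|\lesssim\la t\ra^{-1/2}\min\{1,\la t'+s\ra/\la t\ra\}^n .
\]
Put $L_0=\la t\ra/((m+1)\la s\ra)$. Summing over dyadic $L$, we obtain
\[
\sum_L\mm^{2\nu/n}\lesssim\la t\ra^{-\nu/n}\sum_LL^{-\frac{(n-1)\nu}n}\min\{1,L/L_0\}^{2\nu}\lesssim(m+1)^2\la s\ra^2\la t\ra^{-\nu}.
\]
By Theorem \ref{chain}, the sum over the other lengths costs $C^{m+1}$. So the $m$th term contributes at most $C^{m+1}\|V\|_*^m\la t\ra^{-\nu}$, and the series converges.
\end{proof}

\subsection{Large potentials}

Let $V$ be as in Theorem \ref{main}, and put $V_\lambda(x)=\lambda^{-2}V(x/\lambda)$.

\begin{lemma}\label{allenergy}
The estimate \eqref{unitest} holds for $-\Delta+V_\lambda$, uniformly in $\lambda\in2^{\Z}$.
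\end{lemma}

\begin{proof}
By \eqref{Miz} and scaling, one constant $C_0$ serves for all $V_\lambda$. If $V\in C_0^\infty$, then
\[
\|V_\lambda\|_*\lesssim\min\{\lambda^{n/r-2},\lambda^{n/\bar r-2}\}.
\]
By density, $\|V_\lambda\|_*\to0$ as $\lambda\to0$ or $\lambda\to\infty$ for every $V\in L_0^{n/2,\infty}$. So Proposition \ref{unit} covers all but finitely many $\lambda$, and it suffices to treat a single value, say $\lambda=1$.

Write $V=V'+V''$ with real $V''\in C_0^\infty$, where $V'$ is so small in $L^{n/2,\infty}$ that Proposition \ref{unit} applies to it. Let $R'$ be the resolvent of $-\Delta+V'$. Multiplication by $V''$ maps $X^*$ to $X$, so $T(\zeta)=V''R'(\zeta+i0)$ is bounded on $X$. Near any $\zeta_0\in(1/4,4)$, both $R'(\zeta+i0)$ and $T(\zeta)$ are Fourier transforms of functions of norm $O(\la t\ra^{-\nu})$. Moreover,
\[
(I+T(\zeta))^{-1}=I-V''R(\zeta+i0),\qquad R(\zeta+i0)=R'(\zeta+i0)(I+T(\zeta))^{-1}.
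\]

We follow the proof of Wiener's lemma, as in \cite{Bec}. Let $\chi_0\in C_0^\infty(\R)$ equal $1$ near $0$. Let $B(t)$ be the inverse Fourier transform of
\[
\chi_0\big((\zeta-\zeta_0)/c\big)(I+T(\zeta_0))^{-1}\big(T(\zeta)-T(\zeta_0)\big).
\]
Since $\nu>1$, dominated convergence shows that $\|B\|_{L^1}\le1/2$ for small $c$. Also $\|B(t)\|\lesssim\la t\ra^{-\nu}$. So the $j$-fold convolution power of $B$ is $O(j^{\nu+1}2^{-j}\la t\ra^{-\nu})$. Summing the Neumann series, we see that near $\zeta_0$ the operator $R(\zeta+i0)$ is the Fourier transform of a function of norm $O(\la t\ra^{-\nu})$. A partition of unity finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\psi\in C_0^\infty(1/4,4)$ with $\sum_{\lambda\in2^\Z}\psi(\zeta/\lambda^2)=1$ for $\zeta>0$. Then $\Pac=\sum_\lambda\psi(H/\lambda^2)$. Put $\Psi_\lambda=\lambda^2H(H-i\lambda^2)^{-2}$. For a suitable $\psi_1\in C_0^\infty(1/4,4)$,
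\[
e^{-itH}\psi(H)=\Psi_1R(i)\,e^{-itH}\psi_1(H)\,R(i)\Psi_1 .
\]
By \eqref{Miz}, $R(i)$ maps $L^{p'}$ to $X$, and the same is true uniformly for all $V_\lambda$. Stone's formula, Lemma \ref{allenergy}, its complex conjugate and scaling therefore give
\[
|\la e^{-itH}\psi(H/\lambda^2)f,g\ra|\lesssim\lambda^{2\nu}\la\lambda^2t\ra^{-\nu}\|\Psi_\lambda f\|_{p'}\|\Psi_\lambda g\|_{p'} .
\]
It remains to prove that
\begin{equation}\label{square}
\sum_\lambda\|\Psi_\lambda f\|_{p'}^2\lesssim\|f\|_{p'}^2 .
\end{equation}

Let $f=\sum_{\varrho\in2^\Z}f_\varrho$ be the usual Littlewood--Paley decomposition. Since $1<p'<2$, we have $\sum\|f_\varrho\|_{p'}^2\lesssim\|f\|_{p'}^2$. Let $\frac{2n}{n+3}<\rho\le p'$ and $\gamma=n/\rho-n/p'$. The H\"older and Bernstein inequalities in Lorentz spaces, and \eqref{Miz}, give
\[
\|Vf_\varrho\|_\rho\lesssim\varrho^{2-\gamma}\|f_\varrho\|_{p'},\qquad\|R(i\lambda^2)\|_{L^\rho\to L^{p'}}\lesssim\lambda^{\gamma-2}.
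\]
Taking $\rho=p'$, we get $\|\Psi_\lambda f_\varrho\|_{p'}\lesssim(\varrho/\lambda)^2\|f_\varrho\|_{p'}$.

For $\varrho>\lambda$ we take $\rho<p'$. We write $R=R_0-RVR_0$ at the point $i\lambda^2$, and note that $HR(i\lambda^2)$ is uniformly bounded on $L^{p'}$. This gives $\|\Psi_\lambda f_\varrho\|_{p'}\lesssim(\lambda/\varrho)^\gamma\|f_\varrho\|_{p'}$. Schur's test now yields \eqref{square}.
\end{proof}

\section{Counterexamples}\label{sec:counter}

We prove Theorem \ref{counter}. For bounded real $U$, Duhamel's formula gives
\begin{equation}\label{Duhamel}
\la e^{-i(-\Delta+U)}f,g\ra=\la e^{i\Delta}f,g\ra-i\int UB\,dx+O\big(\|U\|_\infty^2\|f\|_2\|g\|_2\big),
\end{equation}
where $B=\int_0^1(e^{is\Delta}f)(e^{i(1-s)\Delta}g)\,ds$.

\begin{lemma}\label{example}
For every large $\lambda$ there are Schwartz functions $f,g$ and a bounded open set $Z$ with $|Z|\ge1$ that have the following property. Put $a=|Z|^{-2/n}$ and $I=a\|B\|_{L^1(Z)}$. Then, for $p>p_n$,
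\[
a^2\|f\|_2\|g\|_2\lesssim\lambda^{-1}I,\qquad\|f\|_{p'}\|g\|_{p'}\lesssim\lambda^{-(\nu-\nu_n)}I .
\]
\end{lemma}

\begin{proof}
On $\R^d$ we use the free solution
\[
\Gamma_d(s,x)=(\lambda^{-2}+is)^{-d/2}\exp\Big(-\frac{|x|^2}{4(\lambda^{-2}+is)}\Big),\qquad\|\Gamma_d(0)\|_{p'}\sim\lambda^{d/p}.
\]

Let $n\ge5$, and write $x=(x_1,x')$. Put $v=C_1\lambda^2$ with a large constant $C_1$. Let $u(s,x_1)$ be the free solution on $\R$ with datum $e^{ivx_1-x_1^2/4}$, so that
\[
|u(s,x_1)|^2=(1+s^2)^{-1/2}\exp\Big(-\frac{(x_1-2vs)^2}{2(1+s^2)}\Big).
\]
Take $f=u(0)\otimes\Gamma_{n-1}(0)$, $g=\overline{u(1)}\otimes\Gamma_{n-1}(0)$ and $Z=\{|x_1-v|<v/3,\ |x'|<\lambda\}$. Then
\[
B(x)=\int_0^1|u(s,x_1)|^2\,\Gamma_{n-1}(s,x')\Gamma_{n-1}(1-s,x')\,ds .
\]
For $x\in Z$, the first factor has Gaussian decay at scale $1/v$ around $s=x_1/(2v)\in[1/3,2/3]$. For $1/4\le s\le3/4$, the product of the other two factors has modulus comparable to $1$ and $s$-derivative $O(\lambda^2)$. Hence $|B|\sim1/v$ on $Z$ if $C_1$ is large. Therefore
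\[
a\sim\lambda^{-2(n+1)/n},\qquad I\sim a\lambda^{n-1}\sim a\|f\|_2\|g\|_2,\qquad
\frac{I}{\|f\|_{p'}\|g\|_{p'}}\sim\lambda^{\frac{2(n-1)}n(\nu-\nu_n)} .
\]

For $n=4$ we use a Gaussian version of the focusing example of \cite{GV,EGG}. Take $f=g=\Gamma_n(0)$ and $Z=\{\lambda<|x|<2\lambda\}$. For $x\in Z$, the times within $\lambda^{-1/2}$ of $0$ or $1$ contribute an exponentially small amount to $B$. Elsewhere the integrand is $e^{i|x|^2/(4s(1-s))}$ times an amplitude. This amplitude is smooth uniformly in $\lambda$, decays rapidly towards both endpoints, and has size $1$ at $s=1/2$. Stationary phase at $s=1/2$ gives $|B|\sim\lambda^{-1}$. Therefore
\[
I\sim\lambda^{n-3},\qquad a^2\|f\|_2^2\sim\lambda^{n-4},\qquad I/\|f\|_{p'}^2\sim\lambda^{2\nu-3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
We may assume $\varepsilon\le1$. Apply Lemma \ref{example} with $\lambda_j=2^{j^2}$ for all large $j$, and put $\varepsilon_j=2^{-j-1}\varepsilon$. Considering the positive and negative parts of the real and imaginary parts of $B_j$, we find $U_j\in C_0^\infty(Z_j)$ with
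\[
0\le U_j\le\varepsilon_ja_j,\qquad\Big|\int U_jB_j\,dx\Big|\ge\varepsilon_jI_j/5 .
\]
In particular $\|U_j\|_{n/2}\le\varepsilon_j$. Choose $r_j$ so large that $Z_j\subset B(0,r_j)$ and
\[
\sup_{0\le s\le1}\|e^{-is(-\Delta+U_j)}f_j\|_{L^2(|x|>r_j)}\le a_j^2\|f_j\|_2 .
\]
Choose points $x_j$ such that the balls $B(x_j,r_j)$ are disjoint, and put $V=\sum_jU_j(\cdot-x_j)$. This potential is smooth and non-negative, and $\|V\|_{n/2}+\|V\|_\infty\le\varepsilon$.

Translate $f_j$ and $g_j$ by $x_j$. By Duhamel's formula, replacing $V$ by its $j$th term changes $\la e^{-iH}f_j,g_j\ra$ by at most $a_j^2\|f_j\|_2\|g_j\|_2$. Now \eqref{Duhamel}, the free dispersive estimate and Lemma \ref{example} give $|\la e^{-iH}f_j,g_j\ra|\gtrsim\varepsilon_jI_j$ for large $j$. Hence, for every $p>p_n$,
\[
\frac{|\la e^{-iH}f_j,g_j\ra|}{\|f_j\|_{p'}\|g_j\|_{p'}}\gtrsim\varepsilon_j\lambda_j^{\nu-\nu_n}\longrightarrow\infty .\qedhere
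\]
\end{proof}

\appendix
\section{Complex interpolation}\label{app}

We use two standard facts. The first is the multilinear interpolation theorem \cite[Theorem 4.4.1]{BL}. If a multilinear map has norms $M_0$ and $M_1$ on two tuples of Banach spaces, then its norm on the spaces $[\cdot,\cdot]_\theta$ is at most $M_0^{1-\theta}M_1^\theta$.

The second concerns a finite family of Banach couples $(X_j,Y_j)$ and exponents $1\le a_0,a_1\le\infty$. With equal norms,
\[
[\ell^{a_0}(X_j),\ell^{a_1}(Y_j)]_\theta=\ell^a([X_j,Y_j]_\theta),\qquad\frac1a=\frac{1-\theta}{a_0}+\frac\theta{a_1};
\]
see \cite[Section 1.18.1]{Tri}. Applied three times, this identifies the interpolation spaces of the norms $\ell^{a,b}(Y)$ in Section \ref{sec:chain}. Finite families suffice there, because by density the data may be assumed to have compact support.

The resulting space depends on $a_0$ and $a_1$ only through $a$. This is why the space in \eqref{C}, obtained from the exponents $2$ and $1$, coincides with the one obtained from $\rho_0$ and $\rho_1$ in Cases 1 and 2.

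\end{document}
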